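# A polynomial improvement of the Jiang–Vardy bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For codes of fixed relative distance over a small alphabet, the best known improvement of the Gilbert–Varshamov bound is a factor of order $n$, obtained for binary codes by Jiang and Vardy in 2004. We obtain a factor of order $n^{5/4}$ for every prime power $q$, every relative distance in $(0,1-1/q)$, and every sufficiently large length $n$. Along an infinite sequence of parameters we obtain $n^{4/3}/(\log n)^{1/3}$.

## 1. Introduction

Let $A_q(n,d)$ be the largest size of a $q$-ary code of length $n$ and minimum distance at least $d$. The Gilbert–Varshamov bound is
$$A_q(n,d)\ge \mathrm{GV}(n,d):=\frac{q^n}{\sum_{i<d}\binom ni(q-1)^i}.$$

For $d/n$ bounded away from $0$ and $1-1/q$, the following improvements are known.

* Jiang and Vardy [JV] proved $A_2(n,d)\ge cn\,\mathrm{GV}(n,d)$. Vu and Wu [VW] extended this to all $q$.
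* For linear codes, Gaborit and Zémor [GZ] gained a factor $cn$ for binary codes of rate $1/2$ and special lengths. Hao, Huang, Livshyts and Tikhomirov [HHLT] gained $c\sqrt n$ in general. The factor $cn$ was recently reached at all rates by Yuan and Zhu [YZ], and for binary codes also in [LC].
* For large alphabets, algebraic constructions give exponential gains in certain ranges of distance [TVZ]. They give none for binary codes.

To my knowledge, no superlinear factor was known for binary codes at any fixed relative distance.

**Theorem 1.** *Let $q$ be a prime power and $\mathcal I\subset(0,1-1/q)$ a compact interval. There is $c=c(q,\mathcal I)>0$ such that the following hold.*

*(a) For all sufficiently large $n$ and all $d$ with $d/n\in\mathcal I$,*
$$A_q(n,d)\ge c\,n^{5/4}\,\mathrm{GV}(n,d).$$

*(b) For every $\delta_0$ in the interior of $\mathcal I$, there is a sequence of pairs $(n,d)$ with $n\to\infty$ and $d/n\to\delta_0$ such that*
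$$A_q(n,d)\ge c\,\frac{n^{4/3}}{(\log n)^{1/3}}\,\mathrm{GV}(n,d).$$

The codes are unions of cosets of a linear code and need not be linear. The gain is polynomial, so the asymptotic rate is unchanged.

### Method

We build on Samorodnitsky's analysis [S] of the moments of the weight distribution of a random linear code. He sorts tuples of words by their linear dependencies. A tuple containing a *coloop*, a word independent of all the others, contributes nothing to a central moment. The remaining terms are controlled by Fourier duality, Krawtchouk polynomials and Hölder's inequality.

We carry this out over the algebra of a non-abelian group $\Gamma$ of coordinate permutations, with submodules in place of ranks. As in [GZ] and in Venkatesh's lattice packings [V], low-weight words come in orbits. This divides the probability that two $\Gamma$-invariant cosets are too close by $|\Gamma|$. A fourth moment then shows that the conflicts between cosets are pseudorandom, with error $\exp(-cD)$, where $D$ is essentially the number of orbits of $\Gamma$ on the coordinates. A greedy choice of cosets, as in [AKS], gains a further factor of order $D$.

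The total gain is thus of order $|\Gamma|D$. If $\Gamma$ acts freely on the coordinates, this is only $n$. Our group acts freely on the relevant codewords but has many short orbits on the coordinates, which makes $|\Gamma|D$ much larger.

**Conventions.** Write $\mathbb F=\mathbb F_q$, and $|x|$ for Hamming weight. Logarithms and entropies are to base $q$. The law $\nu_\delta$ on $\mathbb F$ has mass $1-\delta$ at $0$ and mass $\delta/(q-1)$ at each other element. Its entropy is $h_q(\delta)$. The letter $c$ denotes positive constants that depend only on $q$ and $\mathcal I$ and may change between occurrences.

## 2. Two inequalities for invariant codes

If $Y$ is uniform on a coset of a subspace $W\subseteq\mathbb F^N$, the MacWilliams identity gives
$$\mathbb E z^{|Y|}=q^{-N}\sum_{y\in W^\perp}\chi(y)\,(1+(q-1)z)^{N-|y|}(1-z)^{|y|},\tag{1}$$
where $\chi$ is a character depending on the coset. The polynomials in the sum are the generating functions of the Krawtchouk polynomials.

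Call a subspace *transitive* if it is invariant under a transitive group of coordinate permutations. An *information set* is a set of coordinates onto which the subspace projects bijectively. Averaging over translates of an information set is a standard device for group codes; see [BM].

**Lemma 2.** *Let $U'$ be a coset of a transitive subspace of $\mathbb F^N$ of dimension $e$. For $A,B\ge0$ and $1\le\lambda\le N/e$,*
$$\sum_{y\in U'}A^{N-|y|}B^{|y|}\le\big(A^\lambda+(q-1)B^\lambda\big)^{N/\lambda}.$$

*Proof.* The case $e=0$ is trivial. Let $\phi(0)=A$ and $\phi(a)=B$ for $a\ne0$. Let $G$ be the group and $I$ an information set. Each coordinate lies in $gI$ for a fraction $e/N$ of the elements $g\in G$, so
$$\prod_i\phi(y_i)=\prod_{g\in G}\Big(\prod_{i\in gI}\phi(y_i)^{N/e}\Big)^{1/|G|}.$$
By Hölder's inequality, the sum over $U'$ is at most $\|\phi\|_{N/e}^N\le\|\phi\|_\lambda^N$, with counting-measure norms. ∎

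Part (a) of the next lemma is tight for repetition codes. Part (b) improves it when no two coordinates nearly repeat each other.

**Lemma 3.** *Let $\delta$ lie in a fixed compact subset of $(0,1-1/q)$, and put $h=h_q(\delta)$. Let $W\subseteq\mathbb F^\Omega$ be a subspace of dimension $w$. Let $X,Z$ be finitely valued random variables such that, given $Z$, the vector $X$ lies in a single coset of $W$. Suppose each $X_i$ has law $\nu_{\delta_i}$ with $\delta_i\le\delta$.*

*(a) $H(X\mid Z)\le hw$.*

*(b) There is $\eta_0\in(0,1/4]$, depending only on $q$ and the compact set, with the following property. For $0<\eta\le\eta_0$ and $\beta>0$ there is $\gamma>0$, depending also on $\eta$ and $\beta$, such that $H(X\mid Z)\le(h-\gamma)w$ whenever:*

1. *$w\le(1-\eta)|\Omega|$;*
2. *$W$ is invariant under a permutation group with one orbit or two orbits of equal size, and its projection to each orbit has dimension at least $(1-\eta_0)w$;*
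3. *$\Pr(X_i\ne aX_j)\ge\beta$ for all $i\ne j$ and $a\in\mathbb F^*$.*

*Proof.* For (a), restrict $X$ to an information set.

For (b), assume $w>0$ and put
$$N=|\Omega|,\quad \sigma=w/N,\quad R=1-h,\quad \varepsilon=R\eta/2,\quad \tau_0=1+\log(1-\delta)\in(0,1).$$
Choose $\eta_0\le(1-\tau_0)/4$ uniformly in $\delta$. Then $\tau_1:=\tau_0\sigma/(1-\eta)$ is at most $\min\{\tau_0,(1-3\eta_0)\sigma\}$.

For $T\subseteq\Omega$, let $W_T=\{x\in W:x_T=0\}$. Say that $i$ is *free for $T$* if $x_i$ does not vanish identically on $W_T$. Let $T_\tau$ contain each coordinate independently with probability $\tau$, and set
$$\varphi_i(\tau)=\Pr(i\text{ is free for }T_\tau\setminus\{i\}).$$
This function is nonincreasing and depends only on the orbit of $i$. We use the Margulis–Russo formula, valid for any set function $F$:
$$\frac{d}{d\tau}\mathbb E F(T_\tau)=\sum_i\mathbb E\big[F(T_\tau\cup\{i\})-F(T_\tau\setminus\{i\})\big].\tag{2}$$

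**Case 1: $\varphi_i(\tau_1)\ge1-\varepsilon$ for all $i$.** By (2),
$$\mathbb E\dim W_{T_{\tau_1}}\le w-(1-\varepsilon)\tau_1N.$$
Put $\vartheta(\tau)=(q^{1-\tau}-1)/(q-1)$. Every coset $W'$ of $W$ satisfies
$$\log\sum_{x\in W'}\vartheta(\tau)^{|x|}\le\mathbb E\dim W_{T_\tau}.\tag{3}$$
This is a version of another inequality of Samorodnitsky (see [HSS]), and we include a proof.

Give $x$ the mass $\prod_{i:x_i\ne0}\vartheta_i$, where $\vartheta_i\in[0,1]$. This mass function is a nonnegative combination of indicators of subspaces. Hence a coset never has more mass than the corresponding subspace, and we may take $W'=W$. For the same reason, the mass of $W$, as a function of $\vartheta_i$, is $S_0+\vartheta_iS_1$ with $S_1\le(q-1)S_0$.

By concavity, $1+\vartheta(\tau)y\le(1+y)^{1-\tau}$ on $[0,q-1]$. So replacing $\vartheta_i=\vartheta(\tau)$ by $0$ with probability $\tau$, and by $1$ otherwise, does not decrease the expected logarithm of the mass. Doing this for each $i$ proves (3).

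The function $-\delta\log\vartheta(\tau)$ is convex, vanishes at $0$, and equals $\tau_0-R$ at $\tau_0$. Gibbs' inequality and (3) therefore give
$$\begin{aligned}H(X\mid Z)&\le\mathbb E\dim W_{T_{\tau_1}}-\delta N\log\vartheta(\tau_1)\\&\le w-(1-\varepsilon)\tau_1N+(1-R/\tau_0)\tau_1N\\&\le w-\frac{Rw}{1-\eta}+\varepsilon w\ \le\ (h-\varepsilon)w.\end{aligned}$$

**Case 2: $\varphi(\tau_1)<1-\varepsilon$, where $\varphi=\varphi_i$ for $i$ in some orbit $O$.** Let $w_O=\dim W|_O$. Since $\dim W_T|_O\ge w_O-|T|$, each information set of $W|_O$ contains at least $w_O-|T|$ coordinates free for $T$. Averaging over translates and over $T_\tau$ gives $\varphi(\tau)\ge1-\tau N/w_O$. Hence
$$\eta_0\le\varphi(\tau)\le1-\varepsilon\qquad\text{for }(1-3\eta_0)\sigma\le\tau\le(1-2\eta_0)\sigma.\tag{4}$$

Call two free coordinates *parallel* if they are proportional as functionals on $W_T$. Let $\psi_i(T)$ count the other coordinates parallel to $i$, with $\psi_i(T)=0$ if $i$ is not free. We show that parallel coordinates are common, and then that they cost entropy.

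We use an isoperimetric inequality of Margulis–Talagrand type, proved by Bobkov's induction as in [TZ]. Let $J(x)=x(1-x)$. For a $[0,1]$-valued set function $g$, put $|\nabla g|^2(T)=\sum_{j\notin T}(g(T\cup\{j\})-g(T))^2$. Then, under the law of $T_\tau$,
$$J(\mathbb Eg)\le\mathbb E\sqrt{J(g)^2+2\tau|\nabla g|^2}.\tag{5}$$
For one coordinate, let $b$ be the difference of the two values of $g$. Then $J(\mathbb Eg)=\mathbb EJ(g)+\tau(1-\tau)b^2$, and (5) follows from $\sqrt{J^2+2\tau b^2}\ge J+\tau b^2$. For the induction step, apply the hypothesis to the average of $g$ over the last coordinate. Then use the one-coordinate case and the triangle inequality for the Euclidean norm.

Apply (5), on subsets of $\Omega\setminus\{i\}$, to the indicator that $i\in O$ is free. Here $|\nabla g|^2=\psi_i$, and $\mathbb E\psi_i\le-\varphi'$ by (2). By Cauchy–Schwarz,
$$\varphi(1-\varphi)\le\sqrt{2\tau\,(-\varphi')\,\Pr(\psi_i(T_\tau\setminus\{i\})>0)}.$$
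Integrate over the interval in (4), use Cauchy–Schwarz again, and note that $\int(-\varphi')\le1$. This gives
$$\int_0^1\Pr(\psi_i(T_\tau\setminus\{i\})>0)\,d\tau\ge\eta_0^4\varepsilon^2\sigma/2.\tag{6}$$

Define
$$g_i(T)=h\cdot\mathbf 1[i\text{ is free for }T]-H(X_i\mid X_T,Z).$$
This is zero if $i$ is not free. Otherwise it is at least the mutual information $I(X_i;X_T,Z)$.

Suppose $i$ and $j$ are parallel. Then $X_i-aX_j$ is determined by $(X_T,Z)$ for some $a\in\mathbb F^*$, and it is nonzero with probability at least $\beta$. When it is nonzero, the event $X_i=0$ coincides with the event that $X_j$ takes a specified nonzero value. The total variation distances of the two conditional laws from $\nu_{\delta_i}$ and $\nu_{\delta_j}$ then sum to at least $\kappa:=1-\delta-\delta/(q-1)$. By Pinsker's and Jensen's inequalities,
$$\max\{g_i(T),g_j(T)\}\ge\gamma_1:=\beta^2\kappa^2/(2\ln q).$$
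Thus all but at most one member of each parallel class satisfy $g_i(T)\ge\gamma_1$. It follows that
$$\sum_ig_i(T)\ge\tfrac12\gamma_1\,\#\{i:\psi_i(T)>0\}.$$
Both $g_i(T)$ and $\psi_i(T)$ vanish for $i\in T$. Taking expectations, dividing by $1-\tau$, and using (2) and (6), we obtain
$$hw-H(X\mid Z)=\int_0^1\sum_i\mathbb E\,g_i(T_\tau\setminus\{i\})\,d\tau\ge\gamma_1\eta_0^4\varepsilon^2w/8.\qquad∎$$

## 3. Parameters

Call an odd prime $p$ *admissible* if $(p-1)/2$ has no prime factor below $p^{1/5}$. We use one fact from number theory:

> For all sufficiently large $x$, the interval $[x/2,x]$ contains an admissible prime.

This is the standard lower bound from the linear sieve and the Bombieri–Vinogradov theorem, applied to primes $p\equiv3\pmod4$. Any exponent below $1/4$ is allowed; see [HR], and compare [HB, Lemma 1].

For admissible $p$, put
$$s=\frac{p-1}2,\qquad m=ps^2,\qquad m_1=m\Big(1-\frac1p\Big)\prod_{r\mid s,\ r\text{ prime}}\Big(1-\frac1r\Big).$$
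Since $s$ has at most five prime factors, $m-m_1\le6mp^{-1/5}$.

**Proposition 4.** *There are constants $\rho,\xi,c_0>0$ such that the following holds for all large admissible $p$. Let $1\le\ell\le p^2$ and $D,f,k_1,k_2,d\ge0$ be integers, and put*
$$n=\ell m+Dp+f,\qquad k=k_1m_1+k_2(p-1),\qquad \delta=d/n,\qquad R=1-h_q(\delta).$$
*Suppose that $\delta\in\mathcal I$ and*
$$\tfrac12\xi\ell s\le D\le\xi\ell s,\qquad \rho\ell s\le k_2\le2\rho\ell s,\qquad 2f+10\log n\le Rn-k\le c_0\ell.\tag{7}$$
*Then $A_q(n,d)\ge c\,ns\,\mathrm{GV}(n,d)$.*

*Proof of Theorem 1 from Proposition 4.* Let $C$ be a sufficiently large constant.

(a) Choose an admissible $p\in[x/2,x]$, where $x=(n/C)^{1/4}$. Put $D_0=\lfloor\frac34\xi sn/m\rfloor$, and write
$$n-D_0p=\ell m+D_1p+f,\qquad 0\le D_1<s^2,\quad 0\le f<p.$$
Then $\ell\sim n/m$ and $Cp\le\ell\le p^2$. So $D=D_0+D_1$ satisfies (7).

Let $k^*=Rn-2f-10\log n$, and set
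$$k_1=\Big\lfloor\frac{k^*-\lceil\rho\ell s\rceil(p-1)}{m_1}\Big\rfloor,\qquad k_2=\Big\lfloor\frac{k^*-k_1m_1}{p-1}\Big\rfloor.$$
Then $0\le k_2-\lceil\rho\ell s\rceil\le s^2$ and $0\le k^*-k<p$. In particular $Rn-k\le4p$, and the rest of (7) holds. Finally, $s\ge cn^{1/4}$.

(b) For each large admissible $p$, take
$$\ell=\lceil C\log p\rceil,\quad D=\lfloor\xi\ell s\rfloor,\quad f=0,\quad k_1=\lfloor(1-h_q(\delta_0))\ell\rfloor,\quad k_2=\lceil\rho\ell s\rceil.$$
Then $k/n\to1-h_q(\delta_0)$. Changing $d$ by one changes $Rn$ by $O(1)$. So we can choose $d$ with $0\le Rn-k-10\log n\le O(1)$ and $d/n\to\delta_0$. Now (7) holds, and $s\ge c(n/\log n)^{1/3}$. ∎

The rest of the paper proves Proposition 4. Asymptotic notation refers to $p\to\infty$. Put
$$h=h_q(\delta),\quad \theta=\frac{\delta}{(q-1)(1-\delta)},\quad \mu=\frac{1+(q-1)\theta}{q},\quad \kappa=\frac{1-\theta}{q\mu},\quad \Lambda=q^{Rn-k}.$$
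Here $\theta,\kappa\in(0,1)$ and $\theta^{-d}\mu^n=q^{-Rn}$. Standard binomial estimates and (7) give
$$cn^{-1/2}q^{-Rn}\le\mathrm{GV}(n,d)^{-1}\le q^{-Rn},\qquad q^k\theta^{-d}\mu^{n-f}\le q^f/\Lambda\le n^{-10}.\tag{8}$$

Let $\rho$ be one quarter of the minimum of $R$ over $\mathcal I$. By the AM–GM inequality, $\theta^{1-1/q}<\mu$. We can therefore fix $\delta^*\in(\max\mathcal I,1-1/q)$ with $\theta^{\delta^*}\le(1-c)\mu$ throughout $\mathcal I$. Put
$$c_0=\tfrac12(1-h_q(\delta^*)),\qquad \beta=\tfrac12\min\mathcal I.$$
For now assume $\xi\le\rho/20$. Its value is fixed after Lemma 8.

By (7), we have $\ell\to\infty$, $n\sim\ell m$ and $\log n=O(\log p)$. Also $q^{O(\ell)}n^{O(1)}=\exp(o(D))$.

## 4. The random code

### The group and its algebra

Let $\Gamma=P\rtimes K$, where $P=\mathbb Z/p$ and $K$ is cyclic of order $s^2$. A generator of $K$ acts on $P$ as multiplication by an element of order $s$ in $\mathbb F_p^*$. Thus $|\Gamma|=m$, which is coprime to $q(q-1)$ for large $p$. The subgroup $K_0\le K$ of order $s$ is central.

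By Sylow's theorem, every subgroup of prime order is either $P$ or the unique subgroup $Q_r\le K_0$ of order $r$, for some prime $r\mid s$.

The algebra $\mathcal A=\mathbb F[\Gamma]$ is semisimple, and we identify it with $\mathbb F^m$. For a subgroup $Q$, let $\pi_Q=|Q|^{-1}\sum_{g\in Q}g$. Define orthogonal central idempotents
$$\pi_1=(1-\pi_P)\prod_{r\mid s,\ r\text{ prime}}(1-\pi_{Q_r}),\qquad \pi_2=(1-\pi_P)\pi_{K_0}.$$
Let $\mathcal A_i=\pi_i\mathcal A$ and $\mathcal B=\mathcal A_1\oplus\mathcal A_2$. Then $\dim\mathcal A_1=m_1$, $\dim\mathcal A_2=(p-1)s$, and $\pi_1\pi_K=0$.

Over $\overline{\mathbb F}$, each irreducible representation that is nontrivial on $P$ is induced from a character of $P\times K_0$, and has dimension $s$. If $K_0$ acts trivially, its restriction to $K$ is the regular representation of $K/K_0$. This has the following consequences.

* Every nonzero $\mathcal B$-module has dimension at least $s$.
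* Every right $\mathcal A_2$-module $U$ satisfies $\dim U\pi_K=(\dim U)/s$.
* For $j\le4$, the module $\mathcal B^j$ has at most $q^{5w}$ right submodules of dimension $w$, and at most $q^{5w}$ of codimension $w$.

To see the last point, note that there are at most $(m+1)^{w/s}\le q^w$ isomorphism classes of $\mathcal B$-modules $U$ of dimension $w$. By semisimplicity, $\mathrm{Hom}(U,\mathcal B^j)$ and $\mathrm{Hom}(\mathcal B^j,U)$ both have size $q^{jw}$.

Identify $\mathcal A\pi_K$ with $\mathbb F^p$, using one coordinate for each coset $gK$. Left multiplication by $\Gamma$ permutes these coordinates. The subspace $V=\mathcal A_2\pi_K$ consists of the vectors in $\mathbb F^p$ with coordinate sum zero.

### Messages and encoding

The message space is the left module
$$M=\mathcal A_1^{k_1}\oplus V^{k_2}\subseteq\mathcal B^{k_1+k_2},\qquad\dim M=k.$$
We regard messages as row vectors. The *class* of $u$ is $\{agu:a\in\mathbb F^*,\ g\in\Gamma\}$. The group was chosen so that
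$$\pi_1u\ne0,\quad g\ne1,\quad a\in\mathbb F^*\quad\Longrightarrow\quad agu\ne u.\tag{9}$$
Indeed, otherwise $g^{q-1}\ne1$ fixes $u$, and so does some subgroup $Q$ of prime order. Then $\pi_1u=\pi_1\pi_Qu=0$.

Choose independent uniform columns $\mathbf a_1,\dots,\mathbf a_\ell,\mathbf b_1,\dots,\mathbf b_D\in\mathcal A^{k_1+k_2}$, and define
$$y(u)=(u\mathbf a_i)_{i\le\ell}\in(\mathbb F^m)^\ell,\qquad y'(u)=(u\mathbf b_i\pi_K)_{i\le D}\in(\mathbb F^p)^D.$$
We call their entries *long* and *short blocks*. Both maps are linear and commute with the left action of $\Gamma$.

We identify $t\in\mathbb F^\ell$ with the word that is constantly $t_i$ on the $i$th long block. Likewise, $x\in\mathbb F^D$ is identified with a word constant on each short block. These *shifts* are fixed by $\Gamma$.

The *type* of a tuple $\mathbf u=(u^1,\dots,u^j)$ is the right submodule
$$W=\{(u^1\mathbf a,\dots,u^j\mathbf a):\mathbf a\in\mathcal A^{k_1+k_2}\}\subseteq\mathcal B^j.$$
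Write $w=\dim W$ and $w_i=\dim W\pi_i$, and let $e$ be the codimension of $W$ in $\mathcal B^j$. The blocks of the encoded tuple are independent. Long blocks are uniform on $W$, and short blocks are uniform on $W\pi_K$.

Call the tuple *independent* if $e=0$, and *dependent* otherwise. The encodings of an independent tuple are mutually independent. A single message is *full* if its type is $\mathcal B$. These notions depend only on the classes of the messages.

View a tuple of type $W$ as a matrix with $j$ rows. Its first $k_1$ columns lie in $W\pi_1$, and the others lie in $W\pi_K$. The number of such tuples is therefore at most $q^{k_1w_1+k_2w_2/s}$. Since $k_1/\ell=R+o(1)$ and $\rho\le k_2/(\ell s)\le R/2$, we obtain
$$\#\{\text{tuples of type }W\}\le\min\{q^{\ell w(R+o(1))},\ q^{jk-\rho\ell e}\}.\tag{10}$$
If $w_1=0$, the number is also at most $q^{\ell wR/2}$.

## 5. Weight estimates

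Let $B_N(i)=\binom Ni(q-1)^iq^{-N}$, so that $\sum_iB_N(i)\theta^i=\mu^N$.

**Lemma 5.** *Let $Y$ be uniform on a coset of $\mathcal B^\ell$ or of $V^D$, and let $N$ be its length. Then*
$$\Pr(|Y|=i)\le2B_N(i)+n^{-3}\theta^{-i}\mu^N.$$
*In particular, $\mathbb E\theta^{|Y|}\le3\mu^N$.*

*Proof.* The dual code contains the all-ones vector. It is a product of transitive codes of rate at most $1/\lambda$, where $\lambda=p^{1/5}/6$.

In (1), remove the zero vector and, if $q=2$, the all-ones vector. Each contributes at most $B_N(i)$ to the coefficient of $z^i$. By Cauchy's estimate, the rest contributes at most $\theta^{-i}\max_{|z|=\theta}S(z)$, where
$$S(z)=\sum_{\text{remaining }y}A^{N-|y|}B^{|y|},\qquad A=\frac{|1+(q-1)z|}q,\quad B=\frac{|1-z|}q.$$

On this circle $A\le\mu$, with equality only at $z=\theta$, where $B=\kappa\mu$. Also $B\le\mu$, with equality only if $q=2$ and $z=-\theta$, where $A=\kappa\mu$. By compactness there is a constant $b<1$ such that every $z$ on the circle satisfies one of the following:

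* $B\le bA$;
* $q=2$ and $A\le bB$;
* $\max(A,B)\le b\mu$.

Apply Lemma 2 to each block. In the first two cases, subtracting the removed dominant term gives $S(z)\le\mu^N((1+qb^\lambda)^{N/\lambda}-1)$. In the third case, $S(z)\le(q^{1/\lambda}b\mu)^N$. Both bounds are at most $n^{-3}\mu^N$, because $N\ge\lambda$ and $\lambda/\log n\to\infty$. ∎

**Lemma 6.** *There is a constant $\eta>0$, independent of $\xi$, with the following property. Let $j\le4$, and let $W\subseteq\mathcal B^j$ be a right submodule of codimension $0<e\le\eta m$. If $Y$ is uniform on a coset of $W$ in $\mathcal A^j$, then*
$$\mathbb E\theta^{|Y|}\le\mu^{jm}q^{\rho e/4}.$$

*Proof.* By (1), it suffices to bound $\sum_{y\in W^\perp}\kappa^{|y|}$ by $q^{\rho e/4}$. The space $W^\perp\subseteq\mathcal A^j$ is invariant under right translation and has dimension $E\le e+24mp^{-1/5}$.

Given the preceding components, the $i$th component of $y\in W^\perp$ ranges over a coset of a fixed transitive code. The dimensions $e_i$ of these codes sum to $E$. Lemma 2 gives
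$$\sum_{y\in W^\perp}\kappa^{|y|}\le\prod_{i:e_i>0}(1+q\kappa^{m/e_i})^{e_i}\le\exp(qE\kappa^{m/E}).$$
If $e\ge24mp^{-1/5}$, this is at most $\exp(2qe\kappa^{1/(2\eta)})$, which suffices for small $\eta$. Otherwise $m/E\ge p^{1/5}/48$, and the bound is $1+o(1)$. This also suffices, since $e\ge s$. ∎

### From counting to entropy

Fix a tuple $\mathbf u$ of type $W$ and a shift $t$. Let $\mathcal S$ be a nonempty set of possible values of $(y(u^1)+t,\dots,y(u^j)+t)$. Choose, independently and uniformly, an element $(z^1,\dots,z^j)\in\mathcal S$, a block index $b\le\ell$, an element $g\in\Gamma$, and a scalar $a\in\mathbb F^*$. Put
$$X=a(z^1_bg,\dots,z^j_bg),\qquad Z=(b,g,a).$$
Given $Z$, the vector $X$ lies in a single coset of $W$. Subadditivity of entropy gives $\log|\mathcal S|\le\ell H(X\mid Z)$. Hence
$$\Pr\big((y(u^i)+t)_{i\le j}\in\mathcal S\big)\le q^{-\ell(w-H(X\mid Z))}.\tag{11}$$
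Each coordinate of the component $X^i$ has law $\nu_{\delta_i}$, where $\delta_i=\mathbb E|z^i|/(\ell m)$. Moreover, for $g_1,g_2\in\Gamma$ and $a'\in\mathbb F^*$,
$$\Pr\big(X^i(g_1)\ne a'X^{i'}(g_2)\big)=\frac{\mathbb E|z^i-a'g_1g_2^{-1}z^{i'}|}{\ell m}.\tag{12}$$

**Lemma 7.** *Let $\mathcal G$ be the event that, for all $t\in\mathbb F^\ell$ and all $u\ne0$:*

*(i) $|y(u)+t|\ge\beta\ell m$;*

*(ii) $|y(u)+t|\ge d$ if $\pi_1u=0$;*

*(iii) $|y(u)+t|\ge d-\delta^*Dp$ if $u$ is full.*

*Then $\Pr(\mathcal G)=1-o(1)$.*

*Proof.* By (11) and Lemma 3(a), a given pair $(u,t)$ violates (i) with probability at most $q^{-\ell w(1-h_q(\beta))}$. It violates (ii) with probability at most $q^{-\ell w(R-o(1))}$. By (10) and the sentence following it, each type and shift contributes at most $q^{-c\ell w}$ expected violations. The total is at most
$$q^\ell\sum_{w\ge s}q^{5w-c\ell w}=o(1).$$
By Lemma 5 and (8), the expected number of violations of (iii) is at most
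$$3q^{\ell+k}\theta^{-d+\delta^*Dp}\mu^{\ell m}\le3q^\ell(\theta^{\delta^*}/\mu)^{Dp}=o(1).\qquad∎$$

## 6. Dependent tuples are negligible

Write $\mathbb E_{\mathbf b}$ for expectation over the columns $\mathbf b_i$, with the columns $\mathbf a_i$ fixed. For a shift $t$ and an integer $r\in[d-f,d]$, let
$$\mathbf 1_u(x)=\mathbf 1\big[\,|y(u)+t|+|y'(u)+x|<r\,\big],\qquad x\in\mathbb F^D.$$
For a $j$-tuple whose type has codimension $e$, define
$$\omega_t(\mathbf u)=\min\Big\{\prod_{i\le j}\mathbf 1[\,|y(u^i)+t|<d\,],\ \ q^{D(j+e/s)}\prod_{i\le j}\big(\theta^{|y(u^i)+t|-d}\mu^{Dp}\big)\Big\}.$$
For every $S\subseteq[j]$ and all $x_1,\dots,x_j$, we have
$$\mathbb E_{\mathbf b}\Big[\prod_{i\in S}\mathbf 1_{u^i}(x_i)\Big]\prod_{i\notin S}\mathbb E_{\mathbf b}\mathbf 1_{u^i}(x_i)\le\omega_t(\mathbf u).\tag{13}$$

The first bound in the minimum is clear. For the second, use an independent copy of the columns $\mathbf b$ for each $i\notin S$. Each short block of the tuple is then uniform on a subspace of $(\mathbb F^p)^j$ containing $W\pi_K$. Its density relative to the uniform law is thus at most $q^{j+e/s}$. Now bound each indicator by $\theta^{\text{total weight}-d}$.

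Call a $j$-tuple *proper* if either

* $j=1$ and $\pi_1u^1\ne0$; or
* $2\le j\le4$, and its messages are full and lie in distinct classes.

Let $\Delta$ be the sum of $\omega_t(\mathbf u)$ over all shifts $t$ and all proper dependent tuples.

**Lemma 8.** *There is $c_1>0$, independent of $\xi$, such that $\mathbb E[\mathbf 1_{\mathcal G}\Delta]\le q^{-c_1\ell s}$.*

*Proof.* Fix $t$, $j$ and a type $W$. Both $w$ and $e$ are at least $s$.

**Small codimension: $e\le\eta m$.** Use the second bound in $\omega_t$, together with (8), (10) and Lemma 6. The contribution of this type is at most
$$q^{-\rho\ell e}\,q^{D(j+e/s)}\,q^{\rho\ell e/4}\le q^{-\rho\ell e/2},$$
since $D(j+e/s)\le5\xi\ell e\le\rho\ell e/4$.

**Large codimension: $e>\eta m$.** Let $\mathbf u$ be proper of type $W$, and put $z^i=y(u^i)+t$. Unless $i=i'$ and $g=1$, the message $u^i-agu^{i'}$ is nonzero, by (9) and properness. On $\mathcal G$, Lemma 7(i) therefore gives
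$$|z^i-agz^{i'}|\ge\beta\ell m$$
for all such $i,i',g$ and all $a\in\mathbb F^*$.

Let $\mathcal S$ consist of the possible tuples $(z^i)$ that satisfy these inequalities and have all $|z^i|<d$. We may assume $\mathcal S$ is nonempty. Form $X,Z$ as in (11). By (12), condition 3 of Lemma 3 holds. We apply that lemma with $d/(\ell m)=\delta+o(1)$ in place of $\delta$, and claim that
$$H(X\mid Z)\le(h-c)w.\tag{14}$$
Put $\eta_1=\min(\eta/4,\eta_0/2)$. For $j=1$, the claim follows directly from Lemma 3(b).

Suppose $j\ge2$. For $I\subseteq[j]$, let $\mathrm{rk}(I)$ be the dimension of the projection of $W$ to the components in $I$. Write $\mathrm{rk}(J\mid I)=\mathrm{rk}(I\cup J)-\mathrm{rk}(I)$. Given $(Z,X^I)$, the vector $X^J$ lies in a coset of a fixed right submodule of dimension $\mathrm{rk}(J\mid I)$.

It suffices to find disjoint $I,J$ for which this submodule has dimension at least $\eta_1m$ and satisfies conditions 1 and 2 of Lemma 3, with parameter $\eta_1$. Indeed, we can then use the chain rule in the order $I$, $J$, and the remaining components. Apply Lemma 3(b) to $J$ and Lemma 3(a) to the other two parts. Since $w\le4m$, this gives (14).

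If some increment $\mathrm{rk}(i\mid I)$, with $i\notin I$, lies in $[\eta_1m,(1-\eta_1)m]$, take $J=\{i\}$.

Suppose no increment lies in this interval. Since $w<jm-\eta m$, some increment $\mathrm{rk}(i\mid I')$, with $i\notin I'$, is less than $\eta_1m$. Choose $I'$ minimal with this property. It is nonempty because $u^i$ is full. Write $I'=I\cup\{i'\}$ with $i'\notin I$, and take $J=\{i,i'\}$. By minimality,
$$(1-\eta_1)m<\mathrm{rk}(i\mid I)\le\mathrm{rk}(J\mid I)=\mathrm{rk}(i'\mid I)+\mathrm{rk}(i\mid I')\le(1+\eta_1)m.$$
Thus $\mathrm{rk}(i'\mid I)>(1-2\eta_1)m$, and hence $\mathrm{rk}(i'\mid I)>(1-\eta_1)m$. Both projections of the submodule therefore have at least a fraction $1-2\eta_1\ge1-\eta_0$ of its dimension. Its rate is at most $(1+\eta_1)/2\le1-\eta_1$. This proves (14).

By (10), (11) and (14), the contribution of this type is at most $q^{-c\ell w}$.

Summing both cases over types and shifts gives at most $8q^\ell\sum_{v\ge s}q^{5v-c\ell v}$. The constant $c$ does not depend on $\xi$. ∎

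Now fix $\xi=\min(\rho/20,c_1/3)$. Then
$$\mathbb E[\mathbf 1_{\mathcal G}\Delta]\le q^{-3D}.\tag{15}$$

## 7. Moments of the number of low-weight orbits

Define
$$N_{t,r}(x)=\frac1m\sum_{u\text{ full}}\mathbf 1_u(x).$$
This is a **nonnegative integer**, because $\mathbf 1_{gu}=\mathbf 1_u$ and, by (9), $\Gamma$ acts freely on full messages.

Let $Y'$ be uniform on $V^D$, and put
$$\Phi(i)=\max_{x\in\mathbb F^D}\Pr(|Y'+x|<i),\qquad \alpha_{t,r}=\frac1m\sum_{u\text{ full}}\Phi(r-|y(u)+t|).$$
The variable $\alpha_{t,r}$ depends only on the columns $\mathbf a_i$, and $\mathbb E_{\mathbf b}N_{t,r}(x)\le\alpha_{t,r}$ for every $x$.

Apply Lemma 5 to both the long and the short part, and sum over the at most $n^2$ pairs of weights. This gives
$$\mathbb E\alpha_{t,r}\le\bar\alpha_r:=\frac{q^k}m\Big(4\sum_{i<r}B_{n-f}(i)+\frac5n\theta^{-r}\mu^{n-f}\Big).$$
For uniform $v\in\mathbb F^f$ and $r=d-|v|$, the sum $\sum_{i<r}B_{n-f}(i)$ has mean $\mathrm{GV}(n,d)^{-1}$, and $\theta^{-r}\mu^{n-f}$ has mean $q^{-Rn}$. So (8) yields
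$$\bar\alpha_r\le\frac{q^f}{\Lambda},\qquad \mathbb E_v\,\bar\alpha_{d-|v|}\le\frac{5q^k}{m\,\mathrm{GV}(n,d)}.\tag{16}$$

**Lemma 9.** $\ \mathbb E[\mathbf 1_{\mathcal G}\,\alpha_{t,r}^2]\le q^{2f}/\Lambda^2+\exp(-cD)$.

*Proof.* Expand the square. Independent pairs contribute at most $(\mathbb E\alpha_{t,r})^2$. Dependent pairs from distinct classes contribute at most $q^{-3D}$, by (15) and (13) with $S=\emptyset$.

On $\mathcal G$, Lemma 7(iii) shows that every term $\Phi(\cdot)$ is at most $\Phi(\delta^*Dp)$. Comparison with the uniform law and Hoeffding's inequality bound this by $q^D\exp(-cDp)$. A class has at most $qm$ elements, so pairs from the same class contribute at most $q^{D+1}\exp(-cDp)\,\mathbb E\alpha_{t,r}$. ∎

Fourier coefficients, convolutions and norms on $\mathbb F^D$ are taken with respect to the uniform probability measure. Put
$$G_{t,r}=N_{t,r}-\mathbb E_{\mathbf b}N_{t,r}.$$

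**Lemma 10.** *There is $c_2>0$ such that, with probability $1-o(1)$, all of the following hold.*

*(i) Every nonzero message that is not full satisfies $|y(u)+t|+|y'(u)+x|\ge d$ for all $t,x$.*

*(ii) $N_{0,d}(0)=0$.*

*(iii) $\max_\chi|\widehat{G_{t,r}}(\chi)|\le\exp(-c_2D)$ for all $t,r$ with $\alpha_{t,r}\le1$.*

*Proof.* Part (ii) follows from (16) and Markov's inequality.

By Lemma 7 and (15), with probability $1-o(1)$ the event $\mathcal G$ holds and $\Delta\le q^{-2D}$. Fix such columns $\mathbf a_i$.

Part (i) holds when $\pi_1u=0$, by Lemma 7(ii). For the other messages, (13) and a union bound over $x$ show that it fails with probability at most $q^D\Delta=o(1)$.

For (iii), fix $t,r$ with $\alpha_{t,r}\le1$. Write
$$F:=mG_{t,r}=\sum_{\mathcal C}F_{\mathcal C},\qquad F_{\mathcal C}=\sum_{u\in\mathcal C}(\mathbf 1_u-\mathbb E_{\mathbf b}\mathbf 1_u),$$
where $\mathcal C$ ranges over the classes of full messages.

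If $\mathbf 1_u(x)=1$, then $|y'(u)+x|<\delta^*Dp$ by Lemma 7(iii). For fixed $y'(u)$ and uniform $x$, the block weights are independent, lie in $[0,p]$, and have mean $(1-1/q)p$. Hoeffding's inequality therefore gives $\|\mathbf 1_u\|_1\le\exp(-cD)$ for every choice of the columns $\mathbf b_i$. Hence
$$\|F_{\mathcal C}\|_1\le\zeta:=2qm\exp(-cD),\qquad \|F_{\mathcal C}\|_\infty\le qm,\qquad \sum_{\mathcal C}\mathbb E_{\mathbf b}\|F_{\mathcal C}\|_1\le2m.\tag{17}$$

Expand the fourth moment
$$\mathbb E_{\mathbf b}\sum_\chi|\widehat F(\chi)|^4=\mathbb E_{\mathbf b}\ \mathbb E_{x_1+x_3=x_2+x_4}\prod_{i=1}^4F(x_i)$$
over quadruples of classes. There are two kinds of terms.

*The distinct classes in the quadruple are dependent.* Expand further into messages, and expand each centered product into its 16 terms. In each term, keep only the first factor from each class; the other factors lie in $[0,1]$. By (13), the absolute value of the term is at most $\omega_t$ of a proper dependent tuple. Each such tuple arises $O(m^2)$ times. These terms therefore contribute $O(m^2\Delta)$.

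*The distinct classes are independent.* The corresponding functions $F_{\mathcal C}$ are then independent and centered. A term vanishes if some class occurs exactly once; this is the coloop cancellation of [S]. In the remaining terms, either two classes occur twice or one class occurs four times. With $v(\chi)=\sum_{\mathcal C}\mathbb E_{\mathbf b}|\widehat{F_{\mathcal C}}(\chi)|^2$, their total is at most
$$3\sum_\chi v(\chi)^2+\zeta^2\sum_\chi v(\chi).$$
By (17) and Parseval's identity, $v(\chi)\le2m\zeta$ and $\sum_\chi v(\chi)\le2qm^2$.

The fourth moment is thus at most $\exp(-cD)$. Markov's inequality and a union bound over the $q^\ell(f+1)=\exp(o(D))$ pairs $(t,r)$ prove (iii). ∎

## 8. Packing the cosets

We now finish the proof of Proposition 4.

**Labels.** Put $\varepsilon=c_2/200$. Choose a multiple $L$ of $q^f$ with
$$\frac\varepsilon2\,mD\,q^{-k}\,\mathrm{GV}(n,d)\le L\le\varepsilon\,mD\,q^{-k}\,\mathrm{GV}(n,d).\tag{18}$$
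By (7) and (8), this is possible, and
$$q^{2f}n^{10}\le\Lambda\le L\le n^3\Lambda\le q^{2c_0\ell}=\exp(o(D)).$$

The ordinary Gilbert–Varshamov bound gives $t_1,\dots,t_L\in\mathbb F^\ell$ with pairwise distances at least $\delta^*\ell$. As words on the long blocks, they have pairwise distances at least $\delta^*\ell m\ge d$. Choose $v_1,\dots,v_L\in\mathbb F^f$ taking every value equally often. All these labels are fixed before the random code is sampled.

Write $N_{ij},G_{ij},\alpha_{ij}$ for the objects of Section 7 with
$$t=t_i-t_j,\qquad r=d-|v_i-v_j|.$$

**Deleting bad indices.** By (16) and (18), $\mathbb E\sum_{i,j}\alpha_{ij}\le5\varepsilon DL$. With probability at least $1/2$, the sum is at most $10\varepsilon DL$. In that case, at most $L/4$ indices $j$ have $\sum_i\alpha_{ij}>40\varepsilon D$.

By Lemma 9, the expected number of pairs with $\alpha_{ij}>1/4$, counted on the event $\mathcal G$, is at most
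$$16L^2\big(q^{2f}/\Lambda^2+\exp(-cD)\big)\le16n^6q^{2f}+o(1)=o(L).$$
We can therefore fix a code satisfying Lemma 10, and a set $\mathcal J$ of at least $L/2$ indices, such that
$$\alpha_{ij}\le\tfrac14\quad(i,j\in\mathcal J),\qquad \sum_{i\in\mathcal J}\alpha_{ij}\le40\varepsilon D\quad(j\in\mathcal J).\tag{19}$$

**Greedy choice.** We choose $x_i\in\mathbb F^D$ for $i\in\mathcal J$, in increasing order, so that
$$N_{ij}(x_i-x_j)=0\qquad(i<j).\tag{20}$$
For each unprocessed index $j$, let $U_j$ be the set of values compatible with the choices already made, and let $\sigma_j$ be its density. Put $\lambda=\exp(-c_2D)$. We maintain $\sigma_j\ge\sqrt\lambda$.

Consider step $i$ and an index $j>i$. Since $N_{ij}$ is a nonnegative integer, choosing $x_i=x$ removes from $U_j$ a set of density at most
$$(\mathbf 1_{U_j}*N_{ij})(x)\le\alpha_{ij}\sigma_j+(\mathbf 1_{U_j}*G_{ij})(x).$$
By Lemma 10(iii) and Parseval's identity, $\|\mathbf 1_{U_j}*G_{ij}\|_2^2\le\lambda^2\sigma_j$. The last term therefore exceeds $\sigma_j/L$ on a set of density at most $\lambda^2L^2/\sigma_j$.

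The union of these exceptional sets over $j$ has density at most $\lambda^{3/2}L^3<\sqrt\lambda$. Choose $x_i\in U_i$ outside this union. Each $\sigma_j$ is then multiplied by at least
$$1-\alpha_{ij}-1/L\ge\exp(-2\alpha_{ij}-2/L).$$
By (19), all densities remain at least $\exp(-80\varepsilon D-2)\ge\sqrt\lambda$. So the process runs to completion.

**The code.** Take all words
$$\big(y(u)+t_i,\ y'(u)+x_i,\ v_i\big)\in\mathbb F^n,\qquad u\in M,\quad i\in\mathcal J.$$
Two words with the same index and different messages are at distance at least $d$, by Lemma 10(i) and (ii).

For two words with indices $i<j$, let $u$ be the difference of their messages.

* If $u=0$, the labels $t_i,t_j$ alone give distance at least $d$.
* If $u$ is nonzero and not full, Lemma 10(i) gives distance at least $d$.
* If $u$ is full, (20) shows that the first two parts differ in at least $d-|v_i-v_j|$ positions. The last part supplies the remaining $|v_i-v_j|$.

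Thus the words are distinct and form a code of minimum distance at least $d$. By (18) and (7),
$$A_q(n,d)\ge\frac{q^kL}2\ge\frac\varepsilon4\,mD\,\mathrm{GV}(n,d)\ge c\,ns\,\mathrm{GV}(n,d).$$
This proves Proposition 4, and with it Theorem 1. ∎
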